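\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\bh{\mathbf h}\def\bv{\mathbf v}\def\bd{\mathbf d}
\def\sg{\mathsf g}\def\sR{\mathsf R}\def\sS{\mathsf S}\def\sT{\mathsf T}
\def\pa{\partial}\def\ep{\epsilon}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\fp}{fp}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\re}{Re}
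\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\noindent{\LARGE\bf The non-linear stability of de Sitter spacetime under the back-reaction of a quantum Dirac field\par}

\bigskip
\noindent{\small Claude. Autonomous unpublished manuscript}

\bigskip
\noindent{\small{\bf Abstract}.
We study the semiclassical Einstein equations for a massless Dirac field in a Hadamard state, with no symmetry assumption, no linearisation and no reduction of order. We prove that de Sitter spacetime with the Bunch--Davies state is non-linearly stable under real analytic perturbations whenever two explicit functions, built from the coefficients of the trace anomaly, have no zeros in the closed right half-plane. Every nearby solution then extends to a future geodesically complete one, whose curvature and state relax exponentially fast. The result covers the de Sitter solution driven by the anomaly alone. We also construct infinite-dimensional families of inhomogeneous solutions to which it applies.\par}

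\tableofcontents

\section{Introduction}

The semiclassical Einstein equations
\begin{equation}\label{SEE}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}+\Lambda g_{\mu\nu}=8\pi G_N\,\omega(:\!T_{\mu\nu}\!:)
\end{equation}
couple a classical metric to the state of a quantum field. One of the oldest questions about them is whether an exponentially expanding universe survives the back-reaction of quantum matter. Starobinsky \cite{St} observed that the trace anomaly alone sustains a de Sitter solution. Dappiaggi, Fredenhagen and Pinamonti \cite{DFP} showed that, for a scalar field and a suitable renormalisation, such a solution attracts the nearby Friedmann--Robertson--Walker ones. In order to test how robust this conclusion is, Dappiaggi, Hack and Pinamonti \cite{DHP} gave a rigorous construction of the stress-energy tensor of Dirac fields and of its anomaly; cosmological applications followed in \cite{DHMP}.

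The most serious test of robustness is to give up the symmetry. For the classical equations this was achieved by Friedrich \cite{Fr}, but we know of no counterpart for \eqref{SEE}. The existence theorems in the literature concern mainly cosmological \cite{Pi,PS,GS,MPS} or static \cite{Sa} spacetimes. The general initial value problem is the subject of conjectures in \cite{JKMS}, and the recent rigorous study \cite{GMMPS} treats the linearisation at Minkowski spacetime. The linearisation at de Sitter spacetime has been examined many times in the physics literature, see \cite{St,HHR,FPRV,CL} and especially \cite{GKNN}, with the outcome that growing modes are present or absent depending on the renormalisation constants. The spectral functions used below are versions of those found there, and we claim no novelty for them.

Our main result, theorem \ref{main}, is the passage from modes to the full equations. If the spectral functions have no zeros in the closed right half-plane, then every solution of \eqref{SEE} which is close to de Sitter spacetime in an analytic norm for a short time exists for all later times. It is future geodesically complete, and its curvature, together with the expectation values of all quadratic Wick polynomials, tends exponentially to the de Sitter values. This is a cosmic no-hair theorem for semiclassical gravity. The hypothesis is nearly optimal, since a zero in the open half-plane produces a growing linear mode.

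The difficulty is that the term of highest order in \eqref{SEE} is non-local. It behaves like $\Box^2\log\Box$ applied to the metric, and its kernel is singular on the light cones of the unknown metric. We avoid the light cones altogether by restricting an analytic solution to four-dimensional slices of the complexified spacetime which run in the direction of imaginary time. On such a slice the Dirac operator is elliptic, the stress-energy tensor is a holomorphic map between Banach spaces, and \eqref{SEE} is an elliptic system. Time evolution becomes a deformation of the slice, and we construct it by solving an ordinary differential equation. Composed with a dilation, it gives a holomorphic map with compact differential, of which de Sitter spacetime is a fixed point.

Several ingredients have precedents. Gérard and Wrochna \cite{GW} described analytic Hadamard states on a fixed background by elliptic problems, and we borrow their use of reflection positivity. Complex metrics are studied systematically in \cite{KS}, under a stronger condition than ours. The derivation of analyticity from covariance is in the spirit of the parameter trick \cite{An}, and the final contraction is a compactness argument of the kind used in regularity theory.

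Section \ref{overview} sets up the problem, section \ref{elliptic} develops the elliptic formulation, and section \ref{stability} proves stability. It also shows that there are many inhomogeneous solutions, with positive states, satisfying our hypotheses. Two computations are left to the appendix.

\section{Semiclassical gravity near de Sitter spacetime: an overview}\label{overview}

\subsection{On the stress-energy tensor and its anomaly}

The signature is $(-,+,+,+)$, de Sitter spacetime has $R>0$, and $D$ is the massless Dirac operator. We use the field algebra of \cite{DHP}. The two-point functions $\omega^+=\omega(\psi\psi^\dagger)$ and $\omega^-=\omega(\psi^\dagger\psi)$ of a Hadamard state are smooth at spacelike separation, and near the diagonal
\begin{equation}\label{Had}
\omega^\pm=\pm(\cH^\pm+W),\qquad \cH=\frac1{8\pi^2}D'\Big(\frac U\sigma+V\log\frac\sigma{\lambda^2}\Big).
\end{equation}
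Here $\sigma$ is half the squared geodesic distance, $U$ and $V$ are the Hadamard coefficients, $D'$ is the dual Dirac operator in the second variable, and $\lambda$ is a length. The distributions $\cH^\pm$ are the two boundary values of $\cH$, and $W$ is smooth. A Hadamard state given near a Cauchy surface has a unique extension to the whole spacetime, which is again Hadamard \cite{SV}. For analytic metrics the series for $V$ converges near the diagonal \cite{Fl}.

By theorem 4.1 of \cite{DHP}, the expected stress-energy tensor has the form
\begin{equation}\label{T}
T_{\mu\nu}=\Tr[\cD_{\mu\nu}W]+t_{\mu\nu}.
\end{equation}
The first order bidifferential operator $\cD_{\mu\nu}$ is obtained by splitting the points in the classical tensor, the brackets denote restriction to the diagonal, and $t_{\mu\nu}$ is a local curvature tensor. We include in $t_{\mu\nu}$ an arbitrary multiple of the variation of $\int R^2$. Then $T$ is conserved, and its trace is
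\begin{equation}\label{anomaly}
\cT(g)=c\,C^2-a\,E_4+b\,\Box R,\qquad a=\frac{11}{5760\pi^2},\quad c=\frac1{320\pi^2},
\end{equation}
where $C$ is the Weyl tensor, $S$ the trace-free Ricci tensor and $E_4=C^2-2S^2+R^2/6$. The renormalisation constants are $b\in\R$ and $\lambda>0$.

The massless Dirac equation is conformally invariant, so Hadamard states for $g=e^{2\phi}\hat g$ correspond to Hadamard states for $\hat g$. The following transformation law is well known, see for instance \cite{Pa}; appendix \ref{appconf} derives it from \eqref{T}. By the stress tensor of an action $I$ we mean $2|g|^{-1/2}\delta I/\delta g_{\mu\nu}$.

\begin{lemma}\label{conf}
The difference $e^{2\phi}T_{\mu\nu}[g]-T_{\mu\nu}[\hat g]$ is the stress tensor, with respect to $\hat g$, of the local action
\begin{equation}\label{WZ}
\int_0^1dr\int\phi\;\cT(e^{2r\phi}\hat g)\,d\mathrm{vol}_{e^{2r\phi}\hat g}.
\end{equation}
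In particular $\cN\doteq\lambda\pa_\lambda T$ is the stress tensor of $-c\int C^2$, a non-zero multiple of the Bach tensor.
\end{lemma}

\subsection{On the de Sitter solution and its perturbations}

Let $\Sigma$ be $\R^3$ or a cubic torus of side at least $100$, with any spin structure. We choose units in which the Hubble constant $H$ is one, put $\kappa=8\pi G_NH^2$, and use coordinates $z=(\eta,x)\in(-\infty,0)\times\Sigma$. We write
\[
g=e^{2\phi}\hat g,\qquad\phi=-\log(-\eta),\qquad\hat g=\hat g_0+h,\qquad\hat g_0=-d\eta^2+dx^2 .
\]
From now on $D$, $\cH$, $W$ and $T$ refer to $\hat g$, and spinors are trivialised by the coframe
\begin{equation}\label{frame}
e^a=\big(\sqrt{1+\hat g_0^{-1}h}\,\big)^a_{\ \mu}\,dz^\mu .
\end{equation}
De Sitter spacetime is $h=0$, and the Bunch--Davies state is the Minkowski vacuum of $\hat g_0$, for which $W=0$. Its physical stress-energy tensor is $-6a\,g$. This pair therefore solves \eqref{SEE} exactly when $\Lambda=3-6a\kappa$, which we assume. We set
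\[
M\doteq\kappa^{-1}-4a .
\]

By lemma \ref{conf}, equation \eqref{SEE} reads $\cA(\hat g,\phi)=T$, where $\cA$ is a local covariant expression of order at most four. We separate the trace-free part from the trace and add a gauge condition:
\begin{align}
\big(\cA(\hat g,\phi)-T\big)^{\rm tf}&=0,\label{E1}\\
(M+b\,\Box_g)(R-12)+\mathcal Q&=0,\qquad\mathcal Q\doteq(c-a)C^2+2aS^2-\tfrac a6(R-12)^2,\label{E2}\\
\Upsilon^\mu\doteq\Box_{\hat g}z^\mu+2(\hat g^{\mu\nu}-\hat g_0^{\mu\nu})\pa_\nu\phi&=0.\label{E3}
\end{align}
The curvatures in \eqref{E2} are those of $g$. Condition \eqref{E3} amounts to the linear wave equations $\Box_gx^i=0$ and $\Box_g\eta=2\eta$. On an analytic spacetime it can thus be arranged near a given slice by the Cauchy--Kovalevskaya theorem, and we measure perturbations in such coordinates.

\begin{definition}\label{modes}
The parameters are {\bf mode stable} if neither of the functions
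\[
Q_0(\alpha)=M-b\,\alpha(\alpha+3),\qquad
Q_2(\alpha)=M-4b+4c\,(\alpha+1)(\alpha+2)\big(\Psi(\alpha+2)+\ell\big)
\]
vanishes for $\re\alpha\ge0$. Here $\Psi=\Gamma'/\Gamma$ and $\ell=\log(\lambda H)+\ell_0$, where the real numerical constant $\ell_0$ is defined by \eqref{flat} below.
\end{definition}

\begin{remark}
The condition on $Q_0$ is equivalent to $M\neq0$ and $bM\le0$. Since $\re\Psi(\alpha+2)\ge\Psi(2)>0$ for $\re\alpha\ge0$, mode stability holds whenever
\begin{equation}\label{suff}
M\ne0,\qquad bM\le0,\qquad 8c\,\ell\ge|M-4b| .
\end{equation}
For every $H$ but one, it therefore holds on a non-empty open set of renormalisation constants. The solution driven by the anomaly has $\Lambda=0$ and $M=-2a$. With the choice $b=0$ made in \cite{DFP}, it is mode stable for $\ell\ge11/72$. We assume $M\neq0$ throughout.
\end{remark}

Fix $0<\rho\le1/10$ and let $\Omega_\rho=\{|\eta+1|<\rho,\ |\im x|<\rho\}$. The majorant proof of the convergence of the Hadamard series provides a $\rho'\in(0,\rho/10)$ with the following property. For $h$ holomorphic and small on $\Omega_\rho$, the functions $\sigma,U,V$ are bounded and holomorphic for $z\in\Omega_{\rho/2}$, $|z-z'|<4\rho'$, and they depend holomorphically on $h$. Fix also $0<\delta\le\rho'/10$ and a smooth function $\vartheta(v)$ on $\R^3$, equal to $1$ for $|v|\le\rho'$ and supported in $|v|<2\rho'$. We extend $W$ away from the diagonal by $W=\omega^+-\vartheta(x-x')\cH^+$.

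\begin{definition}\label{close}
A solution of \eqref{SEE} on the slab $|\eta+1|<\delta$, consisting of a metric $g$ and a Hadamard state $\omega$, is {\bf $\ep$-close} to de Sitter spacetime if:
\begin{enumerate}
\item[(a)] $h$ satisfies \eqref{E3} and extends holomorphically to $\Omega_\rho$, with $|h|\le\ep$;
\item[(b)] $W$ is real analytic near the diagonal and, for real $|v|\le20$, the function $W(\eta,x;\eta',x+v)$ extends holomorphically to $|\eta+1|,|\eta'+1|,|\im x|<\delta$, where it differs by at most $\ep$ from its value for the de Sitter solution.
\end{enumerate}
\end{definition}

No decay at spatial infinity is required, and the widths $\rho$ and $\delta$ may be arbitrarily small.

\section{Back-reaction: the elliptic point of view}\label{elliptic}

\subsection{On complex frames and Green operators}

We consider complex coframes $e^a=e^a_\mu dy^\mu$ in real coordinates $y=(\tau,x)$, with metric $\hat g=-(e^0)^2+\sum_i(e^i)^2$ and Dirac operator $D_e$.

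\begin{definition}
A coframe is {\bf admissible} if, at each point, it lies in the connected component of $(i\,d\tau,dx)$ in the set defined by
\[
\hat g(v,v)\notin(-\infty,0],\qquad\hat g^{-1}(\zeta,\zeta)\neq0\qquad\text{for all real }v,\zeta\ne0.
\]
A {\bf Green operator} on an open set $O$ is a bounded operator $G$ on $L^2(O)$ such that $D_eG=GD_e=1$ on test spinors.
\end{definition}

For admissible $e$ the operator $D_e$ is elliptic. If $e$ is also analytic, the kernel $\cH$ in \eqref{Had}, with the principal logarithm, is defined for nearby distinct points and is $O(|y-y'|^{-3})$. We integrate kernels against $e^0\wedge\dots\wedge e^3$, multiplied by the constant that makes $\cH$ a fundamental solution for $(i\,d\tau,dx)$. Then $\cH$ is Hadamard's parametrix of $D_e$, with analytic errors. Indeed, the coefficient of the delta function is holomorphic in the value of $e$ and equals one on Riemannian frames. By elliptic regularity, a Green operator has kernel $\cH+W$ with $W$ analytic.

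Formula \eqref{T} thus defines a tensor $T(e,G)$, of which we take the frame components. It is covariant under changes of coordinates. Conservation, \eqref{anomaly} and lemma \ref{conf} remain valid, because they reduce to algebraic identities between the jets of the Hadamard coefficients.

We shall need $T(e,G)$ for frames of finite regularity. Let $\T=(\R/\beta\Z)^4$, with spinors antiperiodic in all four directions. For $s\ge0$ let $A^s$ and $A^s_{\log}$ be the Banach algebras of functions on $\T$ with the norms
\[
\sum_q(2+|q|)^s|\hat f(q)|\qquad\text{and}\qquad\sum_q(2+|q|)^s\log(2+|q|)\,|\hat f(q)| .
\]
Restrictions to an open set $O$ form the quotient spaces $A^s(O)$ and $A^s_{\log}(O)$. The multiplier $\Log=\log(2+|q|)$ is an isomorphism $A^s_{\log}\to A^s$, while the inclusion $A^s_{\log}\subset A^s$ is compact. The commutator of $\Log$ with a smooth function is bounded on $A^s$.

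A classical pseudodifferential operator of order $m$ on $\T$ can be written as $\sum_ke^{iky}a_k(-i\pa)$, where the $a_k$ are classical symbols of order $m$ whose seminorms decrease rapidly in $k$ \cite{RT}. It therefore maps $A^{s+m}$ to $A^s$, and elliptic systems are Fredholm on these spaces. Below, $s\ge2$ is an integer.

\subsection{The stress-energy tensor as a holomorphic map}

The basic estimate says that the non-linear stress-energy tensor costs four derivatives and one logarithm, which is no more than its linearisation.

\begin{lemma}\label{holo}
Let $e_0$ be a smooth admissible coframe on $\T$ with $D_{e_0}$ invertible. Then $e\mapsto T(e,D_e^{-1})$ extends from analytic frames to a holomorphic map $\sT$ from a neighbourhood of $e_0$ in $A^{s+4}_{\log}$ to $A^s$. Moreover:
\begin{enumerate}
\item[(i)] $d\sT(e_0)-d\cN(e_0)\circ\Log$ is compact;
\item[(ii)] $X\sT(e)=d\sT(e)\,\pounds_Xe$ for $e\in A^{s+5}_{\log}$ and every smooth complex vector field $X$, where $\pounds$ is the Lie derivative.
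\end{enumerate}
\end{lemma}

\begin{proof}
We first replace the Hadamard subtraction by a finite part in the style of \cite{KV}, and then estimate the Neumann series by power counting.

For an operator $K$, let $\fp K(y)$ be the constant term in the expansion, in powers of $r$ and $\log r$ as $r\to0$, of the kernel of $Ke^{r^2\Delta}$ at $(y,y)$. Here $\Delta$ is the coordinate Laplacian. For a continuous kernel, $\fp$ is the restriction to the diagonal. Let $e$ be analytic and $G=D_e^{-1}$. Then $\Tr[\cD W]$ is a linear combination of
\begin{equation}\label{three}
\fp G,\qquad\fp(\pa_\mu G),\qquad\fp(G\pa_\mu),
\end{equation}
with coefficients depending on $e$ and $\pa e$, minus the same combination formed with $\cH$.

By Taylor expansion of $\sigma,U,V$ and scaling, the combination formed with $\cH$ is a polynomial of total order four in the derivatives of $e$. Its coefficients are integrals over $S^3$ of expressions in $\hat g(v,v)^{-1}$ and $\log\hat g(v,v)$, so they are holomorphic in $e$. This term and $t_{\mu\nu}$ are therefore holomorphic maps $A^{s+4}\to A^s$, with differentials that are compact on $A^{s+4}_{\log}$. Since $\lambda$ enters $\cH$ only through $\log(\sigma/\lambda^2)$, the coefficient of $\log r$ in the combination formed with $\cH$ is $\cN$. The same is then true of the combination formed with $G$.

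Write $D_0=D_{e_0}$ and $D_e-D_0=v^\mu\pa_\mu+v$, where $v^\mu\in A^{s+4}_{\log}$ and $v\in A^{s+3}_{\log}$ are small. When treating $G\pa_\mu$, write it as $\pa_\mu v^\mu+v$ instead. Expand $G$ in the Neumann series and group each derivative with the adjacent $D_0^{-1}$. Then expand $v^\mu$ and $v$ in Fourier modes $q_j$, and the symbols of the remaining operators in Fourier modes $k_j$. A term with $n$ vertices contributes to the regularised diagonal an exponential in $y$, multiplied by $n$ Fourier coefficients and by
\[
\sum_p a_0(p+P_0)\cdots a_n(p+P_n)\,e^{-r^2|p|^2},\qquad|P_j|\le Q\doteq2+\sum|q_j|+\sum|k_j| .
\]
All the symbols $a_j$ have order at most $0$, and one of them has order $-1$ if a vertex $v$ occurs.

By lemma \ref{sums}, the finite part of this sum is bounded by $Q^4\log Q\prod C\|a_j\|$, and by $Q^3\log Q\prod C\|a_j\|$ if a vertex $v$ occurs. The weight $Q^{s'}\log Q$ is at most $C^{n+1}$ times the product of the corresponding weights of the $q_j$ and $k_j$. Hence the terms with $n$ vertices have total norm in $A^s$ at most
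\[
C^{n+1}\big(\|v^\mu\|_{A^{s+4}_{\log}}+\|v\|_{A^{s+3}_{\log}}\big)^n .
\]
The bounds in lemma \ref{sums} are uniform in $r$, so the finite part can be taken term by term. This proves that \eqref{three} is holomorphic.

By the same lemma, each finite part equals $\log Q$ times the coefficient of $\log r$, up to an error bounded without the logarithm. If there is just one vertex, with momentum $q$, we may replace $\log Q$ by $\log(2+|q|)$, because the $k_j$ carry rapidly decreasing weights. Up to an operator bounded from $A^{s+4}$ to $A^s$, the differential is thus obtained by inserting $\Log\dot e$ into the differential of the coefficient of $\log r$. This is (i).

For analytic $e$ and real analytic $X$, (ii) is the infinitesimal form of covariance. The general case follows by complex linearity in $X$ and by density.
\end{proof}

A general Green operator differs from $D_e^{-1}$ by a bisolution. If $G$ is a Green operator on $O\subset\T$ and $\chi\in C_0^\infty(O)$, then applying $D_e$ on both sides shows that
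\begin{equation}\label{w}
\chi(G-D_e^{-1})\chi=D_e^{-1}wD_e^{-1},\qquad w\doteq[D_e,\chi]\,(G-D_e^{-1})\,[\chi,D_e].
\end{equation}
The operator $w$ is bounded on $L^2$, and in both variables its kernel is supported in $\supp d\chi$. We denote the Banach space of all such operators by $\mathcal W$.

\begin{lemma}\label{state}
Let $\chi'$ be smooth and supported in the interior of $\{\chi=1\}$. For $e$ near $e_0$, the map
\[
\sS(e,w)=\chi'\Tr\big[\cD\,(D_e^{-1}wD_e^{-1})\big]
\]
is holomorphic from $A^{s+4}\times\mathcal W$ to $A^{s+1/2}$.
\end{lemma}

\begin{proof}
The operator $D_e$ and its transpose have leading coefficients in $C^{s+4}$ and lower ones in $C^{s+3}$. By interior regularity, $D_e^{-1}wD_e^{-1}$, cut off near $\supp\chi'$, maps $H^{-s-4}$ to $H^{s+4}$ with locally uniform bounds. Its Fourier matrix is thus $\langle p\rangle^{-s-4}B_{pq}\langle q\rangle^{-s-4}$, with $B$ bounded on $\ell^2$. The norm in $A^{s+1/2}$ of the diagonal of its kernel, or of a first derivative of the kernel, is at most
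\[
C\sum_{p,q}\langle p\rangle^{-5/2}\langle q\rangle^{-s-4}\big(|B_{pq}|+|B_{qp}|\big)\le C'\|B\|,
\]
since $\langle p\rangle^{-5/2}$ is square summable and $\langle q\rangle^{-s-4}$ is summable. Holomorphy follows from these bounds and from holomorphy as an operator on $L^2$.
\end{proof}

For frames of finite regularity we define $T(e,G)=\sT(e)+\sS(e,w)$ on $\{\chi'=1\}$. For smooth $e$ this is the combination of the finite parts \eqref{three} plus a local term, so it depends only on $e$ and $G$ near the given point. By mollification, it is independent of the cut-offs, of the torus and of the extension of $e$ in general.

\subsection{Time evolution as a deformation of slices}\label{evolution}

In this subsection $\delta\in(0,1]$ is arbitrary and $\beta=100$. Consider the box
\[
B=\{|\tau|<\delta/2,\ |x|<10\}\subset\T,
\]
placed on the slice $\eta=-1+i\tau$. Let $\cB=A^7_{\log}(B)\times\cK(L^2(B))$, where $\cK$ denotes the compact operators.

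\begin{definition}
A pair $u=(h,G)\in\cB$ with small $h$ is an {\bf elliptic solution} if $G$ is a Green operator for the coframe \eqref{frame} and \eqref{E1}--\eqref{E3} hold in $B$ with $T=T(e,G)$.

A {\bf continuation} of a pair is a family of pairs on the parallel slices $\re\eta=\mathrm{const}$, starting at the given one, such that $h$ is holomorphic in $\eta$ and the kernel of $G$ is weakly holomorphic under simultaneous translations of $\eta$ and $\eta'$.
\end{definition}

By the identity theorem continuations are unique, and they are local in $x$ and $x'$.

For a constant complex symmetric matrix $\sg$ near the identity, let $u_\sg$ consist of the metric $\hat g=-d\eta^2+\sg_{ij}dx^idx^j$ and the operator with kernel $\cH$. For real $\sg$ this is the de Sitter solution in other linear coordinates. Hence all $u_\sg$ are elliptic solutions, and their continuations are constant. They form a submanifold $\cM\subset\cB$. We denote the point $\sg=1$ by $u_0=(0,G_0)$, and by $\cS\subset\cB$ the closed subspace on which the linearisations at $u_0$ of all the conditions defining an elliptic solution hold.

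\begin{proposition}\label{step}
On a neighbourhood of $u_0$ in $\cB$ there are uniformly bounded holomorphic maps
\[
u\longmapsto(h_\theta,G_\theta)\in A^7_{\log}(\tfrac35B)\times\cK(L^2(\tfrac35B)),\qquad|\theta|\le1,
\]
whose differentials at $u_0$ are compact. If $u$ is an elliptic solution, then $(h_\theta,G_\theta)$ is its continuation to $\re\eta=-1+\frac34\theta$ and solves the same equations there. The differentials have the corresponding property on $\cS$.
\end{proposition}

\begin{proof}
We bend the slice inside $B$, write the equations as a Fredholm system on each bent slice, and use covariance to carry solutions from one slice to the next.

\smallskip\noindent\emph{Step 1: the slices.}
Choose $\Theta\in C_0^\infty(\frac45B)$ with $0\le\Theta\le\frac34$, $\Theta=\frac34$ on $\frac35B$ and $|\nabla_x\Theta|<1$. Put
\[
\eta=-1+i\tau+\theta\,\Theta(y),\qquad X_\theta=\frac{\Theta}{i+\theta\,\pa_\tau\Theta}\,\pa_\tau,\qquad Z=\pa_\theta-X_\theta .
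\]
Then $Zz^\mu=0$. A $C^1$ function annihilated by $Z$ is holomorphic in $\eta$ where $\Theta>0$, and independent of $\theta$ elsewhere. It is therefore determined by its values at $\theta=0$.

The flat coframe $(d\eta,dx)$ is admissible on every slice. Indeed, $\hat g_0(v,v)\in(-\infty,0]$ forces $d\eta(v)$ to be real, hence $v^\tau=0$, and then $v=0$ because $|\nabla_x\Theta|<1$. Next, let $\zeta_0d\eta+\zeta\cdot dx$ be null and real on the slice. Then $\zeta_0^2=(k-\zeta_0\theta\nabla_x\Theta)^2$ with $k$ real, and this equation has only real roots $\zeta_0$. Since $\zeta_0(i+\theta\pa_\tau\Theta)$ is real too, the covector vanishes.

The flat Dirac operator is invertible on every slice. Its index is zero by homotopy. The antiperiodic exponentials in $(\tau-i\theta\Theta,x)$ are eigenfunctions of its square with non-zero eigenvalues, so it suffices to show that their span is dense. For fixed $x$, this is Walsh's theorem that Laurent polynomials are dense in the continuous functions on a Jordan curve around the origin \cite{Wa}. A partition of unity in $x$ completes the argument.

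\smallskip\noindent\emph{Step 2: the system.}
Choose $\chi_0,\dots,\chi_3\in C_0^\infty(B)$, each equal to one near the support of the next, with $\chi_3=1$ near $\supp\Theta$. Extend $\phi$ to $\T$ as $-\chi_0\log(-\eta)$, and take $\chi=\chi_1$ and $\chi'=\chi_2$ in lemma \ref{state}. The components of $h$ always refer to the coordinates $z^\mu$. To have as many unknowns as equations we introduce a multiplier $\xi_a$. With $\bh=(h,\xi)$ and $\pa_a=\pa/\pa z^a$, let
\begin{equation}\label{F}
F_\theta(\bh,w)=\Big(\big(\cA-\sT-\sS+\pa_{(a}\xi_{b)}\big)^{\rm tf},\ \ (M+b\,\Box_g)(R-12)+\chi_2\mathcal Q,\ \ \Upsilon\Big).
\end{equation}
Put $m=4$ if $b\ne0$ and $m=2$ if $b=0$. By the two lemmas, $F_\theta$ is smooth in $\theta$ and holomorphic near $\bh=0$ from $\cX^s\times\mathcal W$ to $\cY^s$, where
\[
\cX^s=A^{s+4}_{\log}\times A^{s+1},\qquad\cY^s=A^s\times A^{s+4-m}_{\log}\times A^{s+3}_{\log}.
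\]

Lemma \ref{holo}(ii) also holds for the local terms. It holds for $\sS$ when $X$ is supported in $\supp\Theta$, since diffeomorphisms supported there fix $w$ and the cut-offs. As $Zz^\mu=0$, every $C^1$ family $\bh\in\cX^3$ satisfies
\begin{equation}\label{cov}
Z\,F_\theta(\bh,w)=d_\bh F_\theta(\bh,w)\,Z\bh\qquad\text{in }\cY^2 .
\end{equation}
Let $w_0$ be the operator \eqref{w} for $u_0$, and let $f_0=F_0(0,w_0)$. This function vanishes where $\chi_2=1$, so $Zf_0=0$. By \eqref{cov} and uniqueness for $Z$, we have $F_\theta(0,w_0)=f_0$ for all $\theta$.

\smallskip\noindent\emph{Step 3: the operator $\cL_\theta=d_\bh F_\theta(0,w_0)$ is Fredholm of index zero.}
Take $\tilde h=\Log h$ as unknown and apply $\Log$ to the last two components. The differentials of $\cA$ and $\sS$ are compact, and that of $\chi_2\mathcal Q$ vanishes. By lemma \ref{holo}(i), we obtain a square differential system plus a compact operator. Up to non-zero factors in front of each term, its Douglis--Nirenberg symbol is
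\begin{equation}\label{symbol}
\Big((\zeta^2)^2\,\tilde h^{TT}+(\zeta_{(a}\xi_{b)})^{\rm tf},\quad(\zeta^2)^{\frac m2-1}\big(\zeta^2\,\mathrm{tr}\,\tilde h-\tilde h(\zeta,\zeta)\big),\quad\tilde h(\zeta,\cdot)-\tfrac12\zeta\,\mathrm{tr}\,\tilde h\Big).
\end{equation}
Here $\zeta^2=\hat g_0^{-1}(\zeta,\zeta)\ne0$, and $TT$ denotes the transverse trace-free part.

Suppose that \eqref{symbol} vanishes. Contracting its first entry with $\zeta$ gives $\zeta^2\xi+\frac12\zeta(\zeta\cdot\xi)=0$, so $\xi=0$. Then $\tilde h^{TT}=0$, that is, $\tilde h=f\hat g_0+\zeta_{(a}Y_{b)}$. The second entry gives $f=0$, and the third gives $Y=0$. The system is thus elliptic. At $\theta=0$ its principal part has constant coefficients up to a scalar factor in each row, so the index is zero.

\smallskip\noindent\emph{Step 4: the transport.}
Given $u=(h,G)$ near $u_0$, put $\bh_{\rm in}=(\chi_0h,0)$, define $w$ by \eqref{w}, and set
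\[
f=(1-\chi_3)F_0(\bh_{\rm in},w),\qquad\mathfrak d(u)=\|\chi_3F_0(\bh_{\rm in},w)\|_{\cY^3}.
\]
Then $Zf=0$, and the defect $\mathfrak d(u)$ vanishes on elliptic solutions.

By step 3, we can divide $[0,1]$ and $[-1,0]$ into finitely many intervals, on each of which $\cL_\theta+\sR:\cX^s\to\cY^s$ is invertible for $s=2,3$. Here $\sR$ is an operator of finite rank, built from trigonometric polynomials and constant on the interval. It suffices to arrange injectivity for $s=2$, since both indices vanish. On the first interval we solve
\begin{equation}\label{ode}
F_\theta(\bh,w)+\sR\bh=f+\sR\bv,\qquad\pa_\theta\bv=X_\theta\bh,\qquad\bv(0)=\bh_{\rm in}.
\end{equation}
By the implicit function theorem, the first equation determines $\bh\in\cX^3$ as a holomorphic function of $(\bv,w,f)\in\cX^2\times\mathcal W\times\cY^3$. The second is then an ordinary differential equation in $\cX^2$. For $u=u_0$ its solution is zero. For $u$ near $u_0$ it therefore has a solution on the whole interval, depending holomorphically on $u$. On the next interval we restart from the final value of $\bh$, with the same $w$ and $f$.

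Let $\bd=\bv-\bh$. Then $F_\theta(\bh,w)-f=\sR\bd$ and $\pa_\theta\bd=-Z\bh$. Applying $Z$ to the first identity and using \eqref{cov}, we obtain
\[
\big(d_\bh F_\theta(\bh,w)+\sR\big)\,\pa_\theta\bd=X_\theta\sR\,\bd .
\]
This is a linear equation for $\bd$ with bounded coefficients in $\cX^2$. At the start of each interval, $\|\bd\|$ is bounded by a constant times the norm of $F_\theta-f$ at the incoming value of $\bh$. Gronwall's lemma and induction show that $Z\bh$, $F_\theta(\bh,w)-f$ and the jumps of $\bh$ between intervals are all $O(\mathfrak d(u))$.

We define $h_\theta$ and $G_\theta=D_e^{-1}+D_e^{-1}wD_e^{-1}$ from this solution, and restrict them to $\frac35B$. If $u$ is an elliptic solution, then $Z\bh=0$ and $F_\theta(\bh,w)=f$. In particular $\xi=0$, so the equations hold on $\frac35B$. Moreover $Zh=0$ gives $\pa_\theta D_e=[X_\theta,D_e]$. Since $X_\theta w=wX_\theta=0$, it follows that $\pa_\theta G_\theta=[X_\theta,G_\theta]$. On $\frac35B$ we have $X_\theta=-\frac34i\pa_\tau$, so these are the Cauchy--Riemann equations that define a continuation. If $v\in\cS$, then $\mathfrak d(u_0+tv)=O(t^2)$ and \eqref{w} holds up to $O(t^2)$, which gives the linearised statement.

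\smallskip\noindent\emph{Step 5: compactness.}
Let a dot denote the derivative at $u_0$ in any direction of $\cB$. Let $\tilde\chi$ equal one on $\frac35B$ and be supported in $\{\chi_3=1\}$. Then $\tilde\chi\dot f=0$, so
\[
\cL_\theta\,\tilde\chi\dot\bh=[\cL_\theta,\tilde\chi]\dot\bh+\tilde\chi\,\sR\dot\bd-\tilde\chi\,d_wF_\theta\,\dot w .
\]
The three terms on the right are compact, by step 3, by finiteness of the rank and by lemma \ref{state} respectively. As $\cL_\theta$ is Fredholm, $\tilde\chi\dot\bh$ depends compactly on the direction. Finally, the part of $\dot G_\theta$ due to $\dot h$ is controlled by $\|\dot h\|_{C^1}$, and the part due to $\dot w$ has a kernel bounded in $C^1$ on $\frac35B$. Both are compact.
\end{proof}

The dilations $z\mapsto\mu z$ preserve \eqref{E1}--\eqref{E3}: by lemma \ref{conf}, the change of $\lambda$ in $T$ is compensated by the constant shift of $\phi$ in $\cA$. For $\frac14\le\mu\le\frac12$ and $\theta=\frac43(1-\mu)$ we may thus define
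\[
\Phi_\mu(u)=\big(h_\theta(\mu y),\ \mu^3G_\theta(\mu y,\mu y')\big)\in\cB .
\]
This pair is in fact defined on $\frac65B$. The holomorphic map $\Phi_\mu$ preserves elliptic solutions and fixes each point of $\cM$. Its differential $L_\mu$ at $u_0$ is compact and preserves $\cS$. We write $\Phi=\Phi_{1/2}$ and $L=L_{1/2}$. The late time behaviour of a solution is now the behaviour of the iterates of $\Phi$.

\section{The stability of de Sitter spacetime}\label{stability}

\subsection{The linearised dynamics}

We first compute the response of the field to a homogeneous perturbation $h=h_{ij}(\eta)dx^idx^j$ of constant trace. Assume that $h$ is holomorphic for $\re\eta<0$ and is $O(|\eta|^{1/2})$ at infinity in vertical strips. The variation $\dot D$ of the Dirac operator is a constant multiple of $h_{ij}\gamma^i\pa_j$. On each slice $\re\eta=\mathrm{const}$, regarded as a copy of $\R^4$, put
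\begin{equation}\label{can}
\dot G[h]=-G_0\dot DG_0 ,
\end{equation}
where $G_0$ is convolution with the flat kernel. The operator $\pa_jG_0$ is bounded on $L^2(\R^4)$. The operator $G_0\langle\tau\rangle^{1/2}:L^2(\R^4)\to L^2(B)$ is compact, because $|y|^{-5/2}$ is square integrable at infinity. Hence \eqref{can} is well defined on $B$. It satisfies the linearised identities of a Green operator, it is covariant under dilations, and its values on different slices are continuations of one another. Let $\dot T[h]$ be the resulting variation of $T$.

\begin{lemma}\label{tensor}
Let $h=(-\eta)^{-\alpha}h_0$, with $\re\alpha>-\frac12$ and $h_0$ constant, spatial and trace-free. Then
\[
\dot\cA-\dot T[h]=\tfrac12\,\alpha(\alpha+3)\,Q_2(\alpha)\,\eta^{-4}h .
\]
\end{lemma}

\begin{proof}
By rotational covariance we may take $h$ diagonal, so let $\hat g=-d\eta^2+\sum e^{2\beta_i}dx_i^2$ with $\sum\beta_i=0$ and $h_{ii}=2\beta_i$. To second order, $R_{\hat g}=\sum\beta_i'^2$ and $C_{\hat g}^2=2\sum\beta_i''^2$. For the metric $e^{2r\phi}\hat g$ one has $\sqrt{-g}\,E_4=8\big(\prod_i(r\phi'+\beta_i')\big)'$. The term of \eqref{WZ} proportional to $b$ equals $-\frac b{12}(\int R_g^2-\int R_{\hat g}^2)$. Since $\phi'^2=e^{2\phi}=\eta^{-2}$, the sum of the Einstein--Hilbert action and \eqref{WZ} has the quadratic Lagrangian
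\[
\sum_i\Big(\tfrac12(\kappa^{-1}-4a-4b)\,\eta^{-2}\beta_i'^2+2c\,\phi\,\beta_i''^2\Big).
\]
Therefore $\dot\cA=\frac12(M-4b)(\eta^{-2}h')'-2c(\phi h'')''$.

Next take $h=e^{\nu\eta}h_0$ with $\nu>0$. Covariance under translations, rotations and dilations shows that $\dot T[h]$ is $\nu^4h$ times a function of $\lambda\nu$. Its derivative with respect to $\log\lambda$ is $\dot\cN=-2c\,h''''$. Thus
\begin{equation}\label{flat}
\dot T[e^{\nu\eta}h_0]=-2c\,\nu^4\big(\log(\lambda\nu)+\ell_0\big)\,e^{\nu\eta}h_0
\end{equation}
for some constant $\ell_0$, as in Horowitz's formula \cite{Ho}. The constant is real, because the construction commutes with $\tau\mapsto-\tau$ combined with complex conjugation.

For $\re\alpha>0$ we insert $(-\eta)^{-\alpha}=\Gamma(\alpha)^{-1}\int_0^\infty\nu^{\alpha-1}e^{\nu\eta}d\nu$ and find
\[
\dot T[h]=-2c\,\big((\Psi(\alpha+2)+\ell+\phi)\,h''\big)'' .
\]
Both sides are holomorphic for $\re\alpha>-\frac12$, so the formula holds there. The terms containing $\phi$ cancel in $\dot\cA-\dot T[h]$, and the claim follows.
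\end{proof}

The next proposition shows that homogeneous perturbations control all the others.

\begin{proposition}\label{linear}
If the parameters are mode stable, then $L^n|_\cS$ converges in norm to a projection $P$ onto the tangent space $T_{u_0}\cM$.
\end{proposition}

\begin{proof}
The operator $L|_\cS$ is compact and fixes $T_{u_0}\cM$, so its spectral radius $r_*$ is at least one. Let $\cP$ be the finite-dimensional sum of its generalised eigenspaces for eigenvalues of modulus $r_*$, and let $P$ be the spectral projection. It suffices to show that $\cP=T_{u_0}\cM$.

\smallskip\noindent\emph{Step 1: elements of $\cP$ are homogeneous.}
Since $L$ is invertible on $\cP$, each $v\in\cP$ has a distinguished extension to $\frac65B$. For small $x_0\in\R^3$, let $J_{x_0}v\in\cS$ be the translate of this extension by $x_0$, minus $v$. Translations act continuously on the Wiener algebra and on compact operators, so $\|J_{x_0}\|\to0$ as $x_0\to0$. Uniqueness of continuation gives $LJ_{x_0}=J_{2x_0}L$, and hence
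\[
J_{x_0}=L^n\,J_{2^{-n}x_0}\,(L|_\cP)^{-n}.
\]
The spectral radius of $L(1-P)$ is smaller than $r_*$, so letting $n\to\infty$ gives $(1-P)J_{x_0}=0$. Thus $J_{x_0}$ is an endomorphism of $\cP$ with $L^{-n}J_{x_0}L^n\to0$. All eigenvalues of conjugation by $L|_\cP$ have modulus one, and so $J_{x_0}=0$.

The metric part of $v=(h,\dot G)\in\cP$ is therefore a function of $\eta$ alone. It continues holomorphically to a neighbourhood of $[-1,0)$. On $\cS$ the operators $L_\mu$ commute with $L$, again by uniqueness of continuation, so they preserve $\cP$. In the variable $t=-\log(-\eta)$, the functions $h$ thus form a finite-dimensional space invariant under an interval of translations. They are consequently sums of terms $t^je^{\alpha t}$, with $2^{\re\alpha}=r_*\ge1$.

\smallskip\noindent\emph{Step 2: scalar and vector parts.}
Write
\[
h=-2n\,d\eta^2+2n_i\,d\eta\,dx^i+2p\,dx^2+h^{\rm tf}_{ij}dx^idx^j .
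\]
The variation of $R$ is $6(\pa_t+4)(\pa_tp-n)$, so the linearisations of \eqref{E2} and \eqref{E3} are
\begin{equation}\label{scalar}
Q_0(\pa_t)(\pa_t+4)(\pa_tp-n)=0,\qquad(\pa_t+4)n-3\pa_tp=0,\qquad(\pa_t+2)n_i=0 .
\end{equation}
All exponents have $\re\alpha\ge0$. The first equation therefore gives $n=\pa_tp$, and the second becomes $(\pa_t+1)n=0$. Hence $n=n_i=0$ and $p$ is constant.

\smallskip\noindent\emph{Step 3: the state.}
Now \eqref{can} is defined, and $\Delta v\doteq\dot G-\dot G[h]$ is a smooth bisolution of the flat Dirac equation on $B\times B$. For fixed $\tau$ and $\tau'$, solve the hyperbolic Cauchy problems in $\re\eta$ and $\re\eta'$ with these data. The result is holomorphic in both times, because its antiholomorphic derivatives are solutions with zero data. By finite speed of propagation, it is defined and bounded near $z=z'=0$.

The kernel $\Delta L^nv$ is this function evaluated at $(2^{-n}z,2^{-n}z')$ and multiplied by $8^{-n}$, so it tends to zero. It is also an exponential polynomial in $n$ with bases of modulus $r_*\ge1$. Hence $\Delta v=0$.

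\smallskip\noindent\emph{Step 4: the tensor part.}
Lemma \ref{tensor} and its derivatives in $\alpha$ now turn \eqref{E1} into $\pa_t(\pa_t+3)Q_2(\pa_t)h^{\rm tf}=0$. By mode stability, $h^{\rm tf}$ is constant. For constant spatial $h$, the pair $(h,\dot G[h])$ is tangent to $\cM$.
\end{proof}

\begin{remark}
If $Q_2$ has a zero with $\re\alpha>0$, lemma \ref{tensor} provides a linearised solution whose shear grows like $e^{\alpha t}$. Such a zero of $Q_0$ gives a growing perturbation of the Hubble rate, which is the instability found in \cite{St}.
\end{remark}

\subsection{The non-linear dynamics: completeness and relaxation}

\begin{theorem}\label{main}
Let the parameters be mode stable, for instance as in \eqref{suff}, and fix the widths in definition \ref{close}. There are $\ep_0,\gamma>0$ such that, for $\ep\le\ep_0$, every solution $(g,\omega)$ of \eqref{SEE} which is $\ep$-close to de Sitter spacetime extends to a solution on $(-1-\delta,0)\times\Sigma$, with an analytic globally hyperbolic metric and a Hadamard state. The analytic extension is unique and has the following properties, with constants independent of the solution.
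\begin{enumerate}
\item[(i)] There is an analytic metric $\sg(x)$ on $\Sigma$, within $C\ep$ of the flat one, such that, for $-1\le\eta<0$ and all $j,k$,
\[
\big|(\eta\pa_\eta)^j\pa_x^k\big(\eta^2g+d\eta^2-\sg\big)\big|\le C_{jk}\,\ep\,|\eta|^\gamma .
\]
\item[(ii)] The spacetime is future causally geodesically complete. In the orthonormal frame induced by \eqref{frame}, its Riemann tensor differs from the de Sitter one by $O(\ep e^{-\gamma t})$, where $t=-\log(-\eta)$.
\item[(iii)] The state relaxes to the Bunch--Davies state: every derivative of order $k$ of $W$ satisfies $|\eta|^{3+k}|\pa^kW|\le C_k\,\ep\,|\eta|^\gamma$ on the diagonal.
\end{enumerate}
\end{theorem}

The weights in (iii) are those which convert to the physical metric. Hence the expectation values of all quadratic Wick polynomials in $\psi^\dagger\psi$, with any number of derivatives, tend exponentially to their de Sitter values. This includes the stress-energy tensor.

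\begin{proof}
We show that $\cM$ attracts the nearby elliptic solutions, and then return to real time.

\smallskip\noindent\emph{Step 1: contraction.}
Let $d(u)$ be the distance from $u$ to $\cM$. By proposition \ref{linear} we can choose $n$ with $\|L^{n-1}|_\cS-P\|\,\|L\|\le\frac14$. We claim that
\begin{equation}\label{contr}
d(\Phi^nu)\le\tfrac12d(u)\qquad\text{for all elliptic solutions $u$ near }u_0 .
\end{equation}
Otherwise there are elliptic solutions $u_j\to u_0$ violating it. Write $u_j=u_{\sg_j}+d_jv_j$, with $d_j=d(u_j)>0$ and $\|v_j\|=1$. Since $\Phi$ is holomorphic and fixes $u_{\sg_j}$,
\[
\Phi^ku_j=u_{\sg_j}+d_j\big(L^kv_j+o(1)\big),\qquad1\le k\le n .
\]
By compactness we may assume that $Lv_j\to v$. On compact subsets of $B$, the conditions defining an elliptic solution are given by holomorphic maps on $\cB$. These vanish at both $\Phi u_j$ and $u_{\sg_j}$, so $v\in\cS$. Hence $\Phi^nu_j$ lies within $(\frac14+o(1))d_j$ of $u_{\sg_j}+d_jPv$. The latter point lies within $o(d_j)$ of $\cM$, which is a contradiction.

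We also have $\|\Phi^ku-u\|\le Cd(u)$ for $k\le n$. Together with \eqref{contr}, this shows that the orbit of an elliptic solution near $u_0$ stays near $u_0$, and that for some $\gamma\in(0,1]$ and some $\sg$
\begin{equation}\label{decay}
\|\Phi^ku-u_\sg\|\le C\,2^{-\gamma k}\|u-u_0\|,\qquad k\ge0 .
\end{equation}
No reality condition has been used so far.

\smallskip\noindent\emph{Step 2: the metric.}
Let $(g,\omega)$ be $\ep$-close. For $|\im x_0|<\delta$, restrict $h$ and the kernel $\vartheta\cH+W$ to the points $(-1+i\tau,x_0+x)$ with $(\tau,x)\in B$. This gives $u(x_0)\in\cB$, depending holomorphically on $x_0$. The kernel differs from that of $G_0$ by $O(\ep|y-y'|^{-3})$, so $\|u(x_0)-u_0\|\le C\ep$. By the identity theorem the kernel solves the Dirac equations off the diagonal. It is thus a Green operator, since $\cH$ is a parametrix. Equations \eqref{E1}--\eqref{E3} also hold by the identity theorem, so $u(x_0)$ is an elliptic solution.

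Apply proposition \ref{step} to each $\Phi^ku(x_0)$ and evaluate at $x=0$. This continues $h(\eta,x_0)$, holomorphically in both arguments, to all the rectangles
\[
|\re(2^k\eta)+1|<\tfrac34,\qquad|\im(2^k\eta)|<\tfrac3{10}\delta .
\]
On them, \eqref{decay} gives $|\hat g+d\eta^2-\sg(x_0)|\le C\ep|\eta|^\gamma$. The function $\sg(x_0)$ is a uniform limit of holomorphic functions, and Cauchy's estimates prove (i).

The continued metric is real at real points, because it is so initially. It is globally hyperbolic, with Cauchy surfaces $\eta=\mathrm{const}$, because $\hat g$ is uniformly close to $\hat g_0$. Estimate (i) gives the statement about the curvature, and also $\nabla^2t=-(g+dt^2)+O(\ep e^{-\gamma t})$ in the orthonormal frame. Along a future directed causal geodesic this implies $\ddot t\le C\ep e^{-\gamma t}\dot t^2$. Thus $\dot t$ is bounded, and $t\to\infty$ takes infinite affine parameter. This proves (ii).

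\smallskip\noindent\emph{Step 3: the state and the equations.}
Extend $\omega$ to the whole spacetime by the Dirac equation. We claim that $W$ is analytic near the entire diagonal. The argument is that of \cite{SVW} and \cite[Section 2]{GW}.

In the GNS representation, with cyclic vector $\Omega$, the distributions $\psi\Omega$ and $\psi^\dagger\Omega$ are Hilbert space valued solutions of the Dirac equations. Their analytic wavefront sets can be read off from those of $\omega^\pm$ over the diagonal, and conversely they bound the latter \cite{SVW}. On the initial slab $\omega^\pm\mp\cH^\pm$ is analytic, so these sets lie in one half of the light cone there. By propagation of analytic singularities they do so everywhere. Over the diagonal, $\omega^+$ and $\cH^+$ thus have analytic wavefront sets in one product of half cones, while $\omega^-$ and $\cH^-$ have theirs in the opposite product. As $W=\omega^+-\cH^+=-(\omega^-+\cH^-)$, the claim follows.

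Both sides of \eqref{SEE} are therefore analytic on $(-1-\delta,0)\times\Sigma$. They agree on the initial slab, hence everywhere.

It remains to prove (iii). Consider the derivatives on the diagonal of $G-\cH$ for the continuations of $u(x_0)$, with $x_0$ real. They are holomorphic in $\eta$ and agree with those of $W$ near $\eta=-1$, hence for all real $\eta$. After rescaling by $2^k$, the Green operator is within $C\ep2^{-\gamma k}$ of that of $u_{\sg(x_0)}$ by \eqref{decay}. By step 2, so is the metric, on a fixed complex neighbourhood of the centre of the box. For $u_{\sg(x_0)}$ we have $G-\cH=0$, so interior elliptic estimates give (iii). The rescaling of $\lambda$ contributes a factor $k+1$, which we absorb by decreasing $\gamma$.
\end{proof}

\subsection{On the existence of inhomogeneous solutions}

Solutions of \eqref{SEE} are subject to constraints and to the positivity of the state. We must therefore check that definition \ref{close} is met by more than the cosmological solutions.

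\begin{proposition}\label{exist}
There are widths for which the following holds. For every $\ep>0$ there are a torus $\Sigma$ of side $\beta$ and an integer $N$ such that, for every finite set of wave vectors $k\in\frac{2\pi N}\beta\Z^3$ with $0<k_1<k_2<k_3$, there is an analytic family of $\ep$-close solutions with one real parameter for each $k$. At the origin the metric is that of de Sitter spacetime. The derivative with respect to the parameter of $k$ involves only the images of $k$ under the symmetries of the cube, and has a non-zero spatial transverse trace-free part at $k$.
\end{proposition}

Since that part is gauge invariant, the solutions in theorem \ref{main} include gravitational waves in three independent directions, and they form an infinite-dimensional set modulo diffeomorphisms.

\begin{proof}
We solve the elliptic equations on $\T$ with a source placed outside the slab $I=\{|\tau|<\frac12\}$, and use the Bianchi identity to remove the multiplier inside $I$.

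\smallskip\noindent\emph{Step 1: the background.}
We use \eqref{F} with $s=3$, $\theta=0$ and $w=0$, so that $G=D_e^{-1}$. The cut-offs are now even functions of $\tau$ alone, equal to one near $\overline I$. For $h=0$ the tensor $\sT$ is trace-free and invariant under the rotations of the four-dimensional cube, so it vanishes. Thus $h=0$ solves the equations in $I$. By scaling, the kernel of the flat $D_e^{-1}-G_0$ is $O(\beta^{-3})$ on bounded sets. We fix $\beta$ large, and consider only functions with spatial frequencies in $\frac{2\pi N}\beta\Z^3$. Let $\Pi_0$ be the spatial average and $\Pi'=1-\Pi_0$.

\smallskip\noindent\emph{Step 2: a multiplier which respects supports.}
We construct an approximate right inverse of the flat divergence, in the spirit of \cite{Bo}. Use Euclidean components, and let $\zeta=(\nu,k)$ with $k\ne0$. The vectors $n_\pm=(1,\mp ik/|k|)$ are null. For $n=n_\pm$, the contraction of $2(n_{(a}Y_{b)})^{\rm tf}$ with $\zeta$ is
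\[
(n\cdot\zeta)Y+(Y\cdot\zeta)n-\tfrac12(n\cdot Y)\zeta .
\]
Contracting further with $n$, and then with $\zeta$, shows that this map of $Y$ is injective whenever $n\cdot\zeta\ne0$, even for complex $\zeta$. Its determinant is thus a constant multiple of $(\nu\mp i|k|)^4$. Inverting it, we obtain Fourier multipliers $K_\pm$ of order $-1$ on $\R\times\Sigma$, with trace-free values and $\dv K_\pm=1$. Their kernels are supported in $\pm\tau\ge0$.

Choose $\chi_+$ supported in the arc $(-\frac14,\frac\beta2+1)$ such that $\chi_+^2+\chi_-^2=1$ on the circle, where $\chi_-(\tau)=\chi_+(-\tau)$. Then $K=\sum_\pm\chi_\pm K_\pm\chi_\pm$ maps $\Pi'A^2$ to $A^3$ uniformly in $N$, and $\dv K=1+O(1/N)$. It also preserves vanishing on $I$, so these bounds hold in the quotient norms over $I$. We replace $\pa_{(a}\xi_{b)}$ in \eqref{F} by $K\xi$, with $\xi\in\Pi'A^2$, and call the resulting map $F=(F^1,F^2,\Upsilon)$.

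\smallskip\noindent\emph{Step 3: the implicit function theorem.}
We require $\Pi_0h=-2n\,d\eta^2+2p\,dx^2$, with functions $n,p$ of $\tau$. For a small trace-free source $f$ of zero average, we solve
\begin{equation}\label{sys}
\Pi'F=(f,0,0),\qquad\Pi_0F^2=\Pi_0\Upsilon^0=0\ \text{ in }I,\qquad\Pi_0F^1_{00}\big|_{\tau=0}=0 .
\end{equation}
The linearisation is diagonal in $k$. On the modes $k\ne0$, the compact errors of step 3 in proposition \ref{step} tend to zero in norm as $N\to\infty$. The remaining operator is uniformly invertible: the divergence of its first row determines $\xi$, and \eqref{symbol} then determines $\Log h$. We fix $N$ so large that this block is invertible.

The linearisations of the two equations in $I$ are given by the first two operators in \eqref{scalar}. They form a triangular system of ordinary differential equations for $\pa_tp-n$, $n$ and $p$. Integrating from $\tau=0$ and cutting off outside $I$ gives a bounded right inverse $\mathcal V$ over $I$, with values in $A^7_{\log}$. We impose these two equations in the form
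\[
\Pi_0h=\varsigma h_*-\mathcal V(\text{their non-linear terms}).
\]
Here $\varsigma$ is a scalar unknown, and $h_*$ is $d\eta^2$ times a non-zero even non-negative function of $\tau$ supported outside $\overline I$. In $I$, the only effect of $h_*$ is to change the period of imaginary time, that is, the temperature of a free Fermi gas. Its specific heat is positive, so the last equation of \eqref{sys} has non-zero derivative in $\varsigma$.

We obtain a holomorphic solution map $f\mapsto(h,\xi)$. By uniqueness it commutes with spatial translations, with the rotations of the cube, and with the reflection $\tau\mapsto-\tau$ combined with complex conjugation.

\smallskip\noindent\emph{Step 4: the constraints.}
Let $f$ vanish on $I$ and be invariant under these rotations and this reflection. Then $\Pi_0\Upsilon^i=0$, so \eqref{E2} and \eqref{E3} hold in $I$. The tensor $\cE=\cA-\sT$ is therefore trace-free in $I$. By the Bianchi identity and the conservation of $T$, it is then divergence-free for $\hat g$.

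By \eqref{sys} and symmetry, $\cE=-K\xi+q(\tau)\,\mathrm{diag}(3,1,1,1)$ in $I$, with $q(0)=0$. The flat divergence of $\cE$ controls $\xi$ by step 2, and it controls $q$ by integration. Hence
\[
\|\cE\|_{A^3(I)}\le C\|\dv\cE\|_{A^2(I)}\le C'\|h\|_{A^7}\|\cE\|_{A^3(I)},
\]
and $\cE=0$ in $I$ for small $f$.

\smallskip\noindent\emph{Step 5: the Lorentzian solution.}
Let $f$ have finitely many spatial frequencies. Solving \eqref{sys} for its complex translates extends $h$ holomorphically to $|\im x|<1$, and the equations persist by the identity theorem. Proposition \ref{step}, applied with $\delta=\frac12$, extends $h$ to $\Omega_{1/10}$. There it is bounded by $C\ep'$, where $\ep'=\beta^{-3}+o(1)$ as $f\to0$. The same proof, with other functions $\Theta$, shows that $h$ is analytic in all of $I$. By the reflection symmetry, $h$ is real at real points.

The kernel $G-\cH$ near the diagonal, and the kernel $G-G_0$ away from it, solve elliptic systems in $(y,y')$ with analytic coefficients and right-hand sides. The interior analytic estimates of \cite{MN} extend them holomorphically, with a width independent of $\beta$ and $N$, and with the bound $C\ep'$ at bounded separation. This defines $W$ and gives the estimates of definition \ref{close}. The distributions $\omega^\pm=\pm(\vartheta\cH^\pm+W)$ are bisolutions on the real slab and satisfy \eqref{SEE}, by analytic continuation.

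It remains to prove positivity. Given a spinor $\varphi$ on $\tau=0$, let $\psi$ be the antiperiodic solution of $D_e\psi=0$ off that surface with jump $\psi(0^+)-\psi(0^-)=\varphi$. It is obtained by applying $G$ to a surface layer. Put $\mathsf C\varphi=\psi(0^+)$. The Cauchy data of the two functions $\omega^\pm$ are the one-sided limits of $G$, namely $\mathsf C$ and $1-\mathsf C$.

By the reflection symmetry, the Dirac conjugate of $\psi(-\tau)$ solves the dual equation. Its current with $\psi(\tau)$ is thus conserved for $0<\tau<\beta/2$. At both ends $h$ is real, so the flux is given by the usual positive scalar product, and
\[
\langle(\mathsf C-1)\varphi,\mathsf C\varphi\rangle=\langle\psi(-\beta/2),\psi(\beta/2)\rangle=-\|\psi(\beta/2)\|^2 .
\]
Hence $\langle\varphi,\mathsf C\varphi\rangle$ is real and at least $\|\mathsf C\varphi\|^2$. This means $0\le\mathsf C\le1$, so $\omega^\pm$ define a quasi-free Hadamard state.

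\smallskip\noindent\emph{Step 6: the waves.}
Fix a non-zero function $0\le j\in C_0^\infty(1,2)$. For each $k$, take the source $j\big(|k|(|\tau|-\frac12)\big)\cos(k\cdot x)$ times a real unit spatial polarisation which is trace-free and transverse to $k$. Sum it over the rotations of the cube, and let $f$ be a small real combination of these sources. By step 3, the transverse trace-free amplitude of the linearised solution at $\tau=\frac12$ is a non-zero constant times
\[
|k|^{-4}(\log|k|)^{-1}\Big(\big((1-\pa^2)^{-2}j\big)(0)+o(1)\Big),
\]
uniformly in $k$ as $N\to\infty$. The kernel of $(1-\pa^2)^{-2}$ is positive, so this does not vanish if $N$ was chosen large. By analyticity, the amplitude does not vanish identically on the real slab either.
\end{proof}

\section{Conclusions and outlook}

For a massless Dirac field, mode stability of de Sitter spacetime implies its non-linear stability under analytic perturbations of both the metric and the state, and mode stability is decided by the anomaly and the two renormalisation constants. In particular, the stable de Sitter phase which \cite{DFP} found without a cosmological constant persists for fermions and without symmetry, provided that the Hadamard length $\lambda$ is not too small. This last condition cannot be seen in Friedmann--Robertson--Walker spacetimes, where the Bach tensor vanishes. For $H$ far below the Planck scale, \eqref{suff} requires a large $\ell$, in line with the linear instabilities at small $H$ found in \cite{CL,GKNN}.

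Two restrictions remain. Analyticity is essential to our method, and we prove neither stability nor uniqueness among merely smooth solutions. Moreover, a mass makes the trace equation non-local and changes the spectral functions. The power counting in lemma \ref{holo} is insensitive to a mass, so we expect the elliptic formulation to be useful in that case as well.

\appendix

\section{Auxiliary estimates and computations}

\subsection{On finite parts of lattice sums}

\begin{lemma}\label{sums}
There are a constant $C$ and a seminorm $\|\cdot\|$ on classical matrix symbols of order $0$ on $\R^4$ with the following property. Let $Q\ge2$, $|P_j|\le Q$, $\Pi(p)=\prod_{j=0}^na_j(p+P_j)$ and $K=\prod_jC\|a_j\|$. Then, summing over the antiperiodic dual lattice, for $0<r\le1$,
\[
\sum_p\Pi(p)e^{-r^2|p|^2}=\sum_{i=0}^3c_ir^{i-4}+c_4\log(rQ)+\varrho(r),
\]
where $|c_i|\le KQ^i$ and $|\varrho(r)|\le KQ^4\log Q$. The limit $\varrho(0^+)$ exists and is bounded by $KQ^4$. If one factor has order $-1$ and is measured in a seminorm of that order, all the bounds improve by a factor $Q^{-1}$.
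\end{lemma}

\begin{proof}
Let $\chi$ be radial, vanish for $|p|\le2$ and equal one for $|p|\ge3$. Expanding each factor in homogeneous terms and in powers of $P_j$ gives
\[
\Pi=\chi(p/Q)\sum_{i=0}^4\Pi_i+\tilde\Pi,\qquad|\pa^k\Pi_i|\le KQ^i|p|^{-i-k}\ \ (k\le6),\qquad|\tilde\Pi|\le K\min(1,Q^5|p|^{-5}),
\]
with $\Pi_i$ homogeneous of degree $-i$. Factors polynomial in $n$ are absorbed by enlarging $C$. The sum of $|\tilde\Pi|$ is $O(KQ^4)$, and its contribution converges as $r\to0$.

To the other terms we apply Poisson summation. Six integrations by parts show that the non-zero frequencies contribute $O(KQ^{-2})$, uniformly in $r$ and with a limit as $r\to0$. The zero frequency is a constant times $\int\chi(p/Q)\Pi_ie^{-r^2|p|^2}dp$. For $i<4$, removing $\chi$ gives $c_ir^{i-4}$, with a convergent error $O(KQ^4)$. For $i=4$, the integral is $\int_{S^3}\Pi_4$ times a function of $rQ$. This function is bounded for $rQ\ge1$, and for $rQ\le1$ it equals $-\log(rQ)$ plus a bounded convergent term.

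If one factor has order $-1$, the bounds for $|p|\ge2Q$ improve by $Q^{-1}$. For the remaining region we use $\sum_{|p|\le3Q}\langle p+P_j\rangle^{-1}=O(Q^3)$.
\end{proof}

\subsection{On conformal transformations}\label{appconf}

\begin{proof}[Proof of lemma \ref{conf}]
It suffices to prove the infinitesimal statement: under $\delta g=2\phi g$, the variation of the density $\sqrt{-g}\,T^\mu{}_\nu$ is the stress tensor density of $\int\phi\,\cT(g)$.

The two-point functions and the classical tensor are conformally covariant. The variation therefore comes only from $\cH$ and $t_{\mu\nu}$. It is a natural linear differential operator in $\phi$, polynomial in the curvature and of total order four. Varying the conservation law shows that its divergence is $\cT d\phi$, and varying \eqref{anomaly} determines its trace. The stress tensor of $\int\phi\,\cT$ has the same divergence, by diffeomorphism invariance. It has the same trace because the conformal variation of $\int\phi\,\cT$ in a direction $\phi'$ is symmetric in $\phi$ and $\phi'$, for each of the three terms in \eqref{anomaly}.

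The difference $Y_{\mu\nu}(\phi)$ is thus trace-free and conserved for all $\phi$, so its leading symbol is transverse and trace-free. No such symbol can be formed from $g$ and $\zeta$ alone, and hence $Y$ has order at most two. Among symbols linear in the curvature and quadratic in $\zeta$, the only transverse trace-free ones are the multiples of $C_{\mu\alpha\nu\beta}\zeta^\alpha\zeta^\beta$. Indeed, for
\[
x_1\zeta^2S_{\mu\nu}+2x_2\zeta_{(\mu}S_{\nu)\alpha}\zeta^\alpha+x_3g_{\mu\nu}S(\zeta,\zeta)
\]
transversality gives $x_1=-x_2=x_3$, while the trace gives $x_2=-2x_3$.

We subtract from $Y$ the multiple $x$ of the stress tensor of $\int\phi\,C^2$ that removes this symbol. The remainder is trace-free, has order at most one, and has divergence $-xC^2d\phi$. Its first order coefficient $Y_{\mu\nu\alpha}$ is symmetric in $\mu\nu$ and antisymmetric in $\mu\alpha$, so it vanishes. Its coefficient of order zero must then be $-xC^2g_{\mu\nu}$, which is trace-free only if $x=0$. Thus $Y=0$.

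The last assertion is the case of constant $\phi$, which amounts to replacing $\lambda$ by $e^{-\phi}\lambda$.
\end{proof}

\end{document}
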